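# A Torelli theorem for groups of automorphisms of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group that contains $\mathbb Z^4$ and is not virtually abelian act faithfully on two complex projective K3 surfaces. We prove that the bounded operators intertwining its representations on square integrable functions are spanned by the mean value and by finitely many holomorphic or antiholomorphic algebraic correspondences. In the absence of invariant curves, the representation therefore determines the surface up to complex conjugation. If $\mathbb Z^4$ is replaced by one parabolic element, every measurable conjugacy is still holomorphic or antiholomorphic, with the necessary exception of Kummer examples. The group of birational automorphisms of a general quartic Hessian surface, found by Dolgachev and Keum, does not depend on the cubic surface. We show that its representation on functions of mean zero is irreducible and determines the cubic surface up to complex conjugation.

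## 0. Introduction

Let $X$ be a complex projective K3 surface and $\Gamma$ a group of its automorphisms. The holomorphic 2-form of $X$ defines an invariant probability measure, so $\Gamma$ has a unitary representation on $L^2(X)$ and on the subspace $L^2_0(X)$ of functions of mean zero. By the Global Torelli Theorem, $\operatorname{Aut}(X)$ is determined up to finite groups by the Picard lattice, so as an abstract group it does not see the moduli of $X$. For example, Dolgachev and Keum [DK] found generators of $\operatorname{Aut}(\tilde H)$, where $\tilde H$ is the minimal resolution of the Hessian quartic of a general cubic surface. These surfaces depend on four parameters, and the group depends on none.

In this paper we show that the unitary representation retains the moduli. Suppose that $\Gamma$ contains $\mathbb Z^4$ and is not virtually abelian. This holds for $\operatorname{Aut}(X)$ whenever $X$ has an elliptic pencil of Mordell–Weil rank at least 4 and an automorphism of positive entropy. Let $\Gamma$ also act faithfully on a second K3 surface $Y$. We prove that every bounded equivariant operator $L^2_0(X)\to L^2_0(Y)$ comes from holomorphic or antiholomorphic algebraic correspondences (Theorem 5.2). If there are no invariant curves, a nonzero operator can exist only when $Y$ is isomorphic to $X$ or to its complex conjugate, and we obtain a geometric criterion for irreducibility (Corollary 5.3). For measurable conjugacies, one parabolic element can take the place of $\mathbb Z^4$ (Theorem 6.1). For Hessians we obtain irreducible representations of a single group which determine the cubic surface up to complex conjugation (Theorem 7.3).

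The closest earlier results are those of Cantat [Ca] and of Cantat and Dujardin [CD], who classify invariant measures on one surface. The idea of playing two elliptic pencils against each other is theirs. Our theorems can be compared with Ratner's theorem that joinings of horocycle flows are algebraic [Ra], and with the study of joinings of rational maps in [BH]. Here, however, the intertwining operator need not come from a map or from a measure. The general problem of deciding when a measure preserving action has irreducible $L^2_0$ is Problem 4 in [Ve].

The proof starts from Fourier expansion along the fibres of an elliptic pencil. The spectrum of a group $\mathbb Z^4$ of translations is carried by countably many real analytic surfaces in the dual torus. Each of these surfaces satisfies exactly one linear differential equation of second order. From this equation we recover the conformal structure of the base and, by Manin's theorem, a rational function on it. An intertwining operator must respect this function and all its translates under $\Gamma$. This confines the operator to an algebraic correspondence.

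Theorem 5.2 is false with $\mathbb Z^2$ in place of $\mathbb Z^4$, and we do not know what happens for $\mathbb Z^3$. Our method does not apply to groups without parabolic elements. It also does not answer the question in [DK] about the role of the Leech lattice.

## 1. Some known facts

All K3 surfaces are complex and projective, and $\bar X$ denotes the complex conjugate of $X$. An elliptic pencil is a genus one fibration $\pi:X\to B=\mathbb P^1$, possibly without a section. We write $X_b$ for its fibres and $B^\circ$ for its set of regular values. For (1)–(3) we refer to [Hu, Chapters 11 and 15] and [CD, §3].

**(1)** The group $\operatorname{Aut}(X)$ acts on the hyperbolic space of $\operatorname{Pic}(X)$ with finite kernel and discrete image. An element of infinite order is parabolic or loxodromic. A parabolic element preserves exactly one elliptic pencil, so commuting parabolic elements have the same pencil. The nontrivial elements of a subgroup $\mathbb Z^r$, $r\ge2$, are parabolic. A subgroup that is not virtually abelian contains a loxodromic element.

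**(2)** The Mordell–Weil group of the Jacobian of $\pi$ is finitely generated, of rank $\rho(X)-2-\sum_b(m_b-1)$, where $m_b$ is the number of components of $X_b$. It acts faithfully on $X$ by translations along the fibres and has finite index in the stabilizer of the pencil. In particular this stabilizer is virtually abelian.

**(3)** Let $\mathrm{vol}$ be the probability measure proportional to $\Omega\wedge\bar\Omega$, where $\Omega$ is a nonzero holomorphic 2-form. It is invariant under $\operatorname{Aut}(X)$. Its conditional measures on the smooth fibres are the Haar measures, and $\pi_*\mathrm{vol}$ has a smooth positive density on $B^\circ$. Two different pencils define a surjective, generically finite map $X\to B\times B$.

**(4)** Over a disc in $B^\circ$ with coordinate $b$, choose an oriented basis of the local system $\Lambda_b=H_1(X_b,\mathbb Z)$. The Jacobian of $X_b$ becomes $\mathbb C/(\mathbb Z+\mathbb Z\tau(b))$, and a translation $a$ is given by a holomorphic function $z_a(b)$. With $\partial=\partial/\partial b$, put
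$$\mu_a=\partial\tau\,\partial^2z_a-\partial^2\tau\,\partial z_a\quad\text{if $\tau$ is not constant},\qquad \mu_a=\partial z_a\quad\text{otherwise}.$$
The ratios $\mu_a/\mu_{a'}$ do not depend on the choices and are rational functions on $B$. In the first case this is Manin's theorem that the Picard–Fuchs operator sends the logarithm of a section to a rational function ([Ma]; see also [CDMZ]). In the second case the $dz_a$ are holomorphic differentials on a finite cover of $B$.

**(5)** A loxodromic automorphism preserving a singular holomorphic foliation is a *Kummer example* [CF, Théorème 3.1]. This means that $X$ is birational to a finite quotient of an abelian surface and that the automorphism lifts to an affine map. The transcendental lattice of $X$ then has rank at most 5, so $\rho(X)\ge17$.

## 2. Betti maps

Let $A\cong\mathbb Z^r$, $r\ge1$, be a group of translations along $\pi$. We choose $z_a$ additively in $a$, and we extend $z_a$ and $\mu_a$ by linearity to $a\in A_{\mathbb R}=A\otimes\mathbb R$. The first lemma is a version of Manin's theorem of the kernel with real coefficients.

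**Lemma 2.1.** *If $a\in A_{\mathbb R}$ is nonzero, then $\mu_a$ does not vanish identically.*

*Proof.* On the universal cover of $B^\circ$, regard $z_a$ as a section of the bundle $L$ of Lie algebras of the Jacobians. For $a\in A$, a deck transformation changes $z_a$ by a section of $\Lambda$. This cocycle defines a homomorphism $\delta:A\to H^1(B^\circ,\Lambda)$.

Suppose $\delta(a)=0$. Then $a$ has a single-valued logarithm, so for every $n\geq 1$ we have $a=na_n$ with $a_n$ a holomorphic section over $B^\circ$. The graph of $a_n$ is a connected component of the algebraic curve $[n]^{-1}(a)$, so $a_n$ belongs to the Mordell–Weil group. This group is finitely generated, hence $a=0$. Thus $\delta$ is injective, and so is the induced map $A_{\mathbb R}\to H^1(B^\circ,\Lambda\otimes\mathbb C)$.

Now let $a\in A_{\mathbb R}$ and $\mu_a\equiv0$. Then $z_a=\alpha+\beta\tau$ with complex constants $\alpha,\beta$, which can be taken real if $\tau$ is constant. So $z_a$ is the image of a flat section $v$ of $\Lambda\otimes\mathbb C$, or of $\Lambda\otimes\mathbb R$ if $\tau$ is constant. In either case these flat sections inject into the sections of $L$. The cocycle of $a$ is therefore the coboundary of $v$, and $a=0$. ∎

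Let $\Sigma$ be the set of pairs $(b,k)$ with $b\in B^\circ$ and $0\ne k\in\operatorname{Hom}(\Lambda_b,\mathbb Z)$. It is a covering of $B^\circ$ with countably many sheets. Each $k$ defines a character of the Jacobian of $X_b$. Evaluating it on $A$ gives a real analytic map
$$\chi:\Sigma\to\hat A=\operatorname{Hom}(A,\mathbb R/\mathbb Z)\cong\mathbb R^r/\mathbb Z^r.$$
Locally, choose the basis of $\Lambda$ so that $k$ takes on it the values $0$ and $n\neq0$. Put $u=\operatorname{Im}\tau$, and let $z$ be the vector formed by the $z_a$ for a basis of $A$. Then $\chi$ has the local lift
$$\chi=n\,\frac{\operatorname{Im}z}{u}.\tag{2.1}$$
Since $u$ and $u\chi$ are harmonic,
$$\mathcal L\chi=0,\qquad\text{where}\quad \mathcal L=\partial\bar\partial+\frac{\partial u}{u}\,\bar\partial+\frac{\bar\partial u}{u}\,\partial.\tag{2.2}$$

For nonzero $a\in A_{\mathbb R}$, the function $\operatorname{Im}z_a/u$ is not constant. Indeed, if it were equal to $t$, then $z_a-t\tau$ would be constant and $\mu_a$ would vanish. In particular $\chi^{-1}(0)$ has measure zero. Hence *the orbits of $A$ are dense in almost every fibre*.

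Call a point of $\Sigma$ *regular* if the vectors $\partial\chi,\bar\partial\chi,\partial^2\chi,\bar\partial^2\chi\in\mathbb C^r$ are linearly independent there. The argument in the next lemma goes back to C. Segre's work on surfaces satisfying two Laplace equations [Se].

**Lemma 2.2.** *If $r\ge4$, almost every point of $\Sigma$ is regular.*

*Proof.* The nonregular points form a real analytic subset. Suppose that it contains an open set. After shrinking this set, the span $W$ of the four vectors has constant dimension at most 3, and there is a nowhere trivial linear relation among them with smooth coefficients.

We may assume that the coefficient of $\partial^2\chi$ is nonzero. To see this, note that $\chi$ is real, so a relation may be conjugated. If the relation involves only first derivatives, we arrange that it involves $\partial\chi$, apply $\partial$, and use (2.2).

By (2.2), the vectors $\partial\bar\partial\chi$, $\partial^2\bar\partial\chi$ and $\partial\bar\partial^2\chi$ lie in $W$. Applying $\partial$ to the relation gives $\partial^3\chi\in W$, and conjugation gives $\bar\partial^3\chi\in W$. So $W$ is stable under differentiation and is locally constant. It is a proper subspace of $\mathbb C^r$ defined over $\mathbb R$, and is therefore annihilated by some nonzero $a\in A_{\mathbb R}$. Then $\operatorname{Im}z_a/u$ is constant, a contradiction. ∎

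Now let $r\ge4$, and let $A$ act faithfully by translations along pencils $\pi_X$ and $\pi_Y$ on two K3 surfaces. We use the subscripts $X$ and $Y$ for the corresponding objects. Fix a nonzero $a'\in A_{\mathbb R}$. By Lemma 2.1, on each surface the elements $a$ for which $\mu_a/\mu_{a'}$ is constant form a real subspace of dimension at most 2. Choose $a$ outside both subspaces and put
$$f=\mu_a/\mu_{a'}.$$
By (4), this defines nonconstant rational functions $f_X$ and $f_Y$ on the two bases. We also regard them as functions on $\Sigma_X$ and $\Sigma_Y$.

**Lemma 2.3.** *Let $\varphi$ be a real analytic diffeomorphism between small discs of regular points in $\Sigma_X$ and $\Sigma_Y$, such that $\chi_Y\circ\varphi=\chi_X$. Then $f_Y\circ\varphi$ equals $f_X$ or $\overline{f_X}$.*

*Proof.* At a point, the differential operators of order at most 2 without constant term form a space of dimension 5. At a regular point, those annihilating $\chi$ form a line, which is spanned by $\mathcal L$. Hence $\varphi$ carries $\mathcal L_X$ to a multiple of $\mathcal L_Y$. Comparing principal symbols, we find that $\varphi$ is holomorphic or antiholomorphic.

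Suppose that it is holomorphic, and use it to identify the discs. Then $\mathcal L_X=\mathcal L_Y$, so $d\log u_X=d\log u_Y$. Thus $u_Y=cu_X$ and $\tau_Y=c\tau_X+c'$, with real constants $c>0$ and $c'$. The two lifts (2.1) differ by a constant vector. It follows that
$$z_Y=\lambda z_X+\tau_X\,t+s,\qquad \lambda\in\mathbb R\setminus\{0\},\quad s,t\in\mathbb R^r.$$
So the functions $\mu_a$ for $Y$ are those for $X$ multiplied by one nonzero constant, and $f_Y=f_X$.

If $\varphi$ is antiholomorphic, apply the same argument to the holomorphic functions $-\overline{\tau_Y\circ\varphi}$ and $-\overline{z_Y\circ\varphi}$. They have the same imaginary parts as $\tau_Y\circ\varphi$ and $z_Y\circ\varphi$. Since $a$ and $a'$ are real, the ratio formed from them is $\overline{f_Y\circ\varphi}$. ∎

## 3. The spectrum of a group of translations

We keep the assumptions of Lemma 2.3. Let $Q$ be the quotient of $\mathbb P^1(\mathbb C)$ by complex conjugation. Let $h$ denote the composition of $f\circ\pi$ with the projection to $Q$, on either surface. For a Borel set $I\subset Q$, let $X_I$ and $Y_I$ be its preimages under $h$.

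Let $P$ be the operator of averaging over the fibres of $\pi$, and let $1_{X_I}$ denote multiplication by the indicator function of $X_I$. We say that a function is *supported in* a set if it vanishes almost everywhere outside it.

**Proposition 3.1.** *Let $U:L^2(X)\to L^2(Y)$ be a bounded operator commuting with $A$. If $\xi$ is supported in $X_I$ and $P_X\xi=0$, then $U\xi$ is supported in $Y_I$.*

*Proof.* Fourier expansion along the fibres writes $\ker P$ as a direct integral of lines over $\Sigma$. The group $A$ acts on the line at $p$ by the character $\exp(-2\pi i\chi(p))$, and it acts trivially on the image of $P$. So the spectral projection of $A$ attached to a Borel set $R\subset\hat A\setminus\{0\}$ is the projection onto the part of $\ker P$ lying over $\chi^{-1}(R)$.

Put $\Sigma=\Sigma_X\sqcup\Sigma_Y$, and regard $\chi$ and $h$ as maps on $\Sigma$. Cover its regular points by countably many discs $D_i$ of regular points on which $\chi$ is an embedding. Near each of its points, the set
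$$E_{ij}=D_i\cap\chi^{-1}(\chi(D_j))$$
is defined by real analytic equations. Hence the points of $E_{ij}$ that are not interior to it form a null set. Near an interior point, $(\chi|_{D_j})^{-1}\circ\chi$ is a local diffeomorphism. It preserves $h$, by Lemma 2.3 applied to the surfaces to which $D_i$ and $D_j$ belong.

Remove from $\Sigma$ these countably many null sets, the nonregular points, and $\chi^{-1}(0)$. We obtain a Borel set $\Sigma^*$ of full measure on which
$$\chi(p)=\chi(q)\quad\Longrightarrow\quad h(p)=h(q).$$
The set $R=\chi(\Sigma^*\cap h^{-1}(I))$ is Borel, since $\chi$ embeds each $D_i$. Its preimage in $\Sigma^*$ is exactly $\Sigma^*\cap h^{-1}(I)$. The spectral projections attached to $R$ are therefore $1_{X_I}(1-P_X)$ and $1_{Y_I}(1-P_Y)$. An operator commuting with $A$ intertwines spectral projections, so
$$U\,1_{X_I}(1-P_X)=1_{Y_I}(1-P_Y)\,U.$$
Applying this identity to $\xi$ proves the assertion. ∎

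## 4. Correspondences

A *correspondence* between $X$ and $Y$ is an irreducible algebraic surface $Z$ in $X\times Y$ or in $X\times\bar Y$ which maps onto both factors. We give $Z$ its Lebesgue measure class. Distinct correspondences meet in a null set. For a function $\xi$ on $X$ and for almost every $y\in Y$, put
$$T_Z\xi(y)=\sum_{x:\,(x,y)\in Z}\xi(x).$$

**Lemma 4.1.** *Let $\Gamma$ act faithfully on $X$ and $Y$. Assume that $\Gamma$ is not virtually abelian and contains an element that is parabolic on $X$. If a correspondence $Z$ is invariant under the diagonal action, then $\Gamma$ acts ergodically on $Z$. The operator $T_Z:L^2(X)\to L^2(Y)$ is bounded, sends constants to constants, and sends $L^2_0(X)$ into $L^2_0(Y)$.*

*Proof.* A power $g$ of the parabolic element is a translation along a pencil $\pi$. Let $\tilde Z$ be a resolution of $Z$, and let $\tilde Z\to C\to B$ be the Stein factorization of the induced map. After replacing $g$ by a power, we may assume that it acts trivially on $C$.

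A general fibre $\tilde Z_c$ is a smooth connected curve which covers a fibre $X_b$ equivariantly. For almost every $c$, the translation $g$ has dense orbits in $X_b$. Then $\tilde Z_c$ has positive genus and an automorphism of infinite order, so it has genus one. The covering is an isogeny, and $g$ acts on $\tilde Z_c$ as a translation with dense orbits. Such a translation is ergodic. Thus a $\Gamma$-invariant measurable function on $Z$ comes from a function on $C$.

By (2), some element of $\Gamma$ takes $\pi$ to a different pencil. The invariant function also comes from the curve $C'$ attached to that pencil. The map $\tilde Z\to C\times C'$ is surjective and generically finite by (3). By Fubini's theorem the function is constant.

Let $p$ and $q$ be the projections of $Z$ to $X$ and $Y$, of degrees $d_p$ and $d_q$. The measures $p^*\mathrm{vol}$ and $q^*\mathrm{vol}$ are equivalent and invariant, so $q^*\mathrm{vol}=\lambda\,p^*\mathrm{vol}$ for a constant $\lambda$. This gives
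$$\|T_Z\xi\|^2\le\lambda d_pd_q\|\xi\|^2,\qquad \int T_Z\xi=\lambda d_p\int\xi,\qquad T_Z1=d_q.\qquad ∎$$

The hypotheses of the lemma pass to subgroups of finite index. So a finite $\Gamma$-orbit $O$ of correspondences defines a bounded equivariant operator
$$T_O=\sum_{Z\in O}T_Z.$$
Taking $Z$ to be the diagonal, we also recover the known fact that $\Gamma$ is ergodic on $X$.

Call a bounded operator $U:L^2(X)\to L^2(Y)$ *atomic* if there is a measurable family $(\kappa_y)_{y\in Y}$ of finitely supported complex measures on $X$ such that
$$U\xi(y)=\int\xi\,d\kappa_y$$
almost everywhere, for each continuous $\xi$. Testing on a countable dense set of continuous functions shows that $U$ determines $\kappa_y$ for almost every $y$. In particular, $\kappa_{\gamma y}=\gamma_*\kappa_y$ if $U$ commutes with $\gamma$. The operators $T_Z$ are atomic. The operator $E$, which sends $\xi$ to the constant $\int\xi$, is not.

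## 5. Intertwining operators

In this section $\Gamma$ contains $\mathbb Z^4$, is not virtually abelian, and acts faithfully on $X$ and $Y$. By (1) and (2), there is a subgroup $A\cong\mathbb Z^4$ acting by translations along pencils $\pi_X$ and $\pi_Y$. We use the notation of Section 3.

The two pencils have the same stabilizer $\Gamma_\pi$ in $\Gamma$. Indeed, let $\gamma$ preserve $\pi_X$, and let $a\in A$ be nontrivial. By (2), some nonzero powers of $a$ and $\gamma a\gamma^{-1}$ commute. By (1), they have the same pencil on $Y$, so $\gamma$ preserves $\pi_Y$. The converse is symmetric. The subgroup $\Gamma_\pi$ is virtually abelian and hence has infinite index.

We first remove the condition $P_X\xi=0$ from Proposition 3.1.

**Lemma 5.1.** *Let $U:L^2(X)\to L^2(Y)$ be bounded and $\Gamma$-equivariant. There is a constant $c$ such that $U_0=U-cE$ satisfies $U_0\,1_{X_I}=1_{Y_I}\,U_0$ for every Borel set $I\subset Q$.*

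*Proof.* Take $\gamma\notin\Gamma_\pi$. Put $\pi_1=\pi_X$ and $\pi_2=\pi_X\circ\gamma$, with averaging operators $P_1$ and $P_2$. We claim that
$$\xi\text{ is supported in }X_I\text{ and }\int\xi=0\quad\Longrightarrow\quad U\xi\text{ is supported in }Y_I.\tag{5.1}$$

By density, we may assume that $\xi$ vanishes near the singular fibres of $\pi_1$. Let $\omega$ be a smooth area form of mass one on $B$. Write $(\pi_1)_*\mathrm{vol}=m\omega$ and $P_1\xi=\alpha\circ\pi_1$. Define a smooth function $j$ on $X$ by
$$\pi_1^*\omega\wedge\pi_2^*\omega=\deg(\pi_1,\pi_2)\cdot j\,\mathrm{vol}.$$
Then $(\pi_1,\pi_2)$ maps the measure $j\,\mathrm{vol}$ to $\omega\times\omega$.

Let $J\subset Q$ have positive area. Choose a bounded function $\beta$ on $B$, supported in the preimage of $J$, with $\int\beta\omega=1$. Put
$$\eta=\big((m\alpha)\circ\pi_1\big)\,(\beta\circ\pi_2)\,j.$$
This function is square integrable, because $m$ is bounded on the support of $\alpha$. It is supported in $X_I\cap\gamma^{-1}X_J$. Integrating it against functions of $\pi_1$ gives $P_1\eta=P_1\xi$. Integrating it against functions of $\pi_2$ gives $P_2\eta=0$, since $\int m\alpha\,\omega=\int\xi=0$.

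By Proposition 3.1, $U(\xi-\eta)$ is supported in $Y_I$. By the same proposition and equivariance, $U\eta$ is supported in $\gamma^{-1}Y_J$. So $U\xi$ is supported in $Y_I\cup\gamma^{-1}Y_J$. Using two disjoint sets $J$, we obtain (5.1).

Now take a partition $Q=I_1\sqcup I_2$ into sets of positive area. By (5.1), there is a function $g\in L^2(Y)$ with the following property for $i=1,2$: if $\xi$ is supported in $X_{I_i}$, then $U\xi=(\int\xi)\,g$ outside $Y_{I_i}$. Let $g'$ be the function attached to a second such partition $J_1\sqcup J_2$.

Each set $X_{I_i}\cap\gamma^{-1}X_{J_l}$ has positive volume by (3). Applying $U$ to a function of integral one supported there, we find that $g=g'\circ\gamma$ outside $Y_{I_i}\cup\gamma^{-1}Y_{J_l}$. These four complements cover $Y$. Hence $g=g'\circ\gamma$ for every $\gamma\notin\Gamma_\pi$.

The complement of a proper subgroup generates the group. Taking the two partitions equal, we see that $g$ is $\Gamma$-invariant, so it is a constant $c$ by ergodicity. The identity $g=g'\circ\gamma$ then shows that $c$ does not depend on the partition.

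Thus $U-cE$ sends functions supported in $X_I$ to functions supported in $Y_I$. This holds trivially when $I$ or its complement is null. Applying it to both $I$ and its complement proves the lemma. ∎

**Theorem 5.2.** *Let $\Gamma$ be a group which contains $\mathbb Z^4$ and is not virtually abelian. Let it act faithfully by automorphisms on K3 surfaces $X$ and $Y$. Then there are only finitely many finite $\Gamma$-orbits $O_1,\dots,O_N$ of correspondences between $X$ and $Y$. The operators*
$$E,\ T_{O_1},\ \dots,\ T_{O_N}$$
*form a basis of the space of bounded $\Gamma$-equivariant operators $L^2(X)\to L^2(Y)$.*

*Proof.* Choose $\gamma_1,\gamma_2,\gamma_3$ in different cosets $\Gamma_\pi\gamma$. On either surface put
$$w_i=f\circ\pi\circ\gamma_i,\qquad h_i=h\circ\gamma_i.$$
For $i\ne l$, the morphism $(w_i,w_l)$ to $\mathbb P^1\times\mathbb P^1$ is surjective and generically finite. So, outside null sets, $(h_i,h_l)$ is a finite covering of $Q\times Q$. This writes $L^2(X)$ and $L^2(Y)$ as direct integrals over $Q\times Q$ of the finite-dimensional spaces of functions on the fibres.

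Let $U$ be a bounded equivariant operator, and let $U_0=U-cE$ be as in Lemma 5.1. Since $U_0$ is equivariant, it intertwines multiplication by all bounded Borel functions of $(h_i,h_l)$. It is therefore given by a measurable family of matrices between the fibres. In other words $U_0$ is atomic, and $\kappa_y$ is supported on the points $x$ with $h_i(x)=h_i(y)$ and $h_l(x)=h_l(y)$.

The measures $\kappa_y$ do not depend on the pair $(i,l)$. So, for almost every $y$ and every atom $x$ of $\kappa_y$,
$$w_i(x)\in\{w_i(y),\overline{w_i(y)}\},\qquad i=1,2,3.$$
The same alternative occurs for two of the three indices. Hence $(x,y)$ lies in one of six fibre products, over $\mathbb P^1\times\mathbb P^1$, of $X$ with $Y$ or with $\bar Y$. The components of these fibre products that dominate the second factor form a finite set $\mathcal Z$ of correspondences, which does not depend on $U$. We can write
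$$\kappa_y=\sum_{Z\in\mathcal Z}\ \sum_{x:\,(x,y)\in Z}K_Z(x,y)\,\delta_x,$$
with measurable functions $K_Z$ determined almost everywhere. Put $K_Z=0$ for $Z\notin\mathcal Z$.

Equivariance gives $K_{\gamma Z}\circ\gamma=K_Z$. So a correspondence with $K_Z\neq0$ has a finite orbit. By Lemma 4.1, applied to its stabilizer, $K_Z$ is constant. The constant is the same along the orbit. Thus $U_0$ is a linear combination of the operators $T_O$ with $O\subset\mathcal Z$.

Conversely, let $O$ be any finite orbit, and apply this result to $U=T_O$. Then $cE$ is atomic, so $c=0$. Uniqueness of the measures $\kappa_y$ gives $O\subset\mathcal Z$. Hence there are finitely many such orbits. The same uniqueness proves linear independence. ∎

**Corollary 5.3.** *Under the hypotheses of Theorem 5.2, $L^2_0(X)$ is a finite direct sum of irreducible representations. Suppose in addition that $\Gamma$ leaves no curve invariant in $X$ or in $Y$, reducible curves included. Then:*

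(i) *if there is a nonzero bounded equivariant operator $L^2_0(X)\to L^2_0(Y)$, then $Y$ is isomorphic to $X$ or to $\bar X$;*

(ii) *$L^2_0(X)$ is irreducible if and only if the identity is the only holomorphic or antiholomorphic automorphism of $X$ that commutes with a subgroup of finite index in $\Gamma$.*

*Proof.* An operator on $L^2_0(X)$ extends by zero on the constants. A linear combination of the $T_{O_i}$ which vanishes on $L^2_0(X)$ is a multiple of $E$, and is therefore zero. So the restrictions of the $T_{O_i}$ form a basis of the equivariant operators $L^2_0(X)\to L^2_0(Y)$. For $Y=X$, this shows that the commutant is finite-dimensional, which gives the first assertion.

Let $Z$ have a finite orbit. Consider the normalization of $X$ in the function field of $Z$. Its branch divisor has a finite $\Gamma$-orbit, so under the additional hypothesis it is empty. By purity of the branch locus and simple connectivity of $X$, the projection $Z\to X$ is birational. The same holds for the other projection. A birational map of K3 surfaces is an isomorphism, so $Z$ is the graph of a holomorphic or antiholomorphic isomorphism commuting with a subgroup of finite index. This proves (i), and (ii) follows from Schur's lemma. ∎

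**Remark 5.4.** Some assumption on the rank is needed. Let $X$ be the Kummer surface of the square of $\mathbb C/\mathbb Z[i]$, and let $\Gamma=\mathrm{PSL}_2(\mathbb Z[i])$, which contains $\mathbb Z^2$. The group permutes the basis of even trigonometric functions with infinitely many orbits. So its commutant is infinite-dimensional.

## 6. Measurable conjugacies

When the operator comes from a map, one translation suffices. The middle step of the proof is an elementary instance of the rigidity of holomorphic webs (cf. [Na]).

**Theorem 6.1.** *Let $\Gamma$ act faithfully on K3 surfaces $X$ and $Y$. Assume that $\Gamma$ is not virtually abelian and contains an element that is parabolic on both. Let $\theta:(X,\mathrm{vol})\to(Y,\mathrm{vol})$ be an equivariant isomorphism of measure spaces. Then at least one of the following holds:*

(i) *$\theta$ agrees almost everywhere with a holomorphic or antiholomorphic isomorphism;*

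(ii) *every element of $\Gamma$ that is loxodromic on $X$ is a Kummer example.*

*In particular, (i) holds if $\rho(X)\le16$.*

*Proof.* Let $g\in\Gamma$ be a translation of infinite order along pencils $\pi_X$ and $\pi_Y$. Locally write $z_g=t_1+t_2\tau$ with $t=(t_1,t_2)$ real. Then
$$dt_1+\tau\,dt_2=(\partial z_g-t_2\,\partial\tau)\,db,$$
so at each point $dt$ is either zero or invertible. By Section 2, $t$ is not constant. It is therefore a local diffeomorphism outside a null set.

Since $g$ is ergodic on almost every fibre, $\theta$ induces an isomorphism $\varphi$ of the bases as measure spaces. By equivariance,
$$\pi_Y\circ\gamma\circ\theta=\varphi\circ\pi_X\circ\gamma\quad\text{almost everywhere, for every }\gamma\in\Gamma.\tag{6.1}$$
On almost every fibre, $\theta$ conjugates two ergodic translations. It pulls back a character to an eigenfunction, hence to a multiple of a character. So it agrees almost everywhere on the fibre with an affine isomorphism of real tori. Thus
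$$t_Y(\varphi(b))=M\,t_X(b)+v,\qquad M\in\mathrm{GL}_2(\mathbb Z),\quad v\in\mathbb Z^2.$$
There are countably many choices of $M$, $v$ and local charts. Up to a null set, the base is therefore a countable union of Borel sets on each of which $\varphi$ agrees with a real analytic local diffeomorphism.

Choose $\gamma_0\in\Gamma$ preserving neither pencil. This is possible because a group is not the union of two proper subgroups. The pair $(\pi,\pi\circ\gamma_0)$ gives local coordinates at general points of both surfaces. By (6.1), there are a coordinate bidisc $V=D_1\times D_2\subset X$ and a real analytic open embedding $\Theta:V\to Y$ which agrees with $\theta$ on a set of positive measure.

On almost every disc $\{b\}\times D_2$, and on almost every disc $D_1\times\{b\}$, the map $\theta$ agrees almost everywhere with a real analytic map. The identity theorem and Fubini's theorem give $\theta=\Theta$ almost everywhere on $I\times D_2$, for a set $I\subset D_1$ of positive measure. A second application, in the other direction, gives $\theta=\Theta$ almost everywhere on $V$.

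Let $\ell_\gamma$ be the field of complex lines $\ker d(\pi_X\circ\gamma)$. By (2), there are infinitely many different such fields. By (6.1) and continuity, $d\Theta$ takes $\ell_\gamma$ to $\ker d(\pi_Y\circ\gamma)$ at general points of $V$. We distinguish two cases.

Suppose first that four of the fields have a nonconstant cross-ratio $\lambda$. It is a rational function on $X$, so it is nonreal on a dense open set. At a general point of $V$, choose complex linear coordinates in source and target in which three of the lines, and their images, are the two axes and the diagonal. Then $d\Theta=R\oplus R$ for a real linear automorphism $R$ of $\mathbb C$. The fourth line gives $R\lambda=\lambda'R$ for some $\lambda'\in\mathbb C$. Since $\lambda$ is not real, $R$ is complex linear or antilinear. By analyticity, $\Theta$ is holomorphic or antiholomorphic on $V$. Replacing $Y$ by $\bar Y$ if necessary, we assume that it is holomorphic.

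For almost every $b\in D_1$, the affine map $\theta|_{X_b}$ is then holomorphic. Restrict (6.1), with $\gamma=\gamma_0$, to such a fibre. The left side is a rational function on $X_b$ which is constant on almost every fibre of the finite map $\pi_X\circ\gamma_0:X_b\to B$. So $\varphi$ agrees almost everywhere with a rational function.

By (6.1) for $\gamma=1$ and $\gamma=\gamma_0$, the graph of $\theta$ lies, up to a null set, in finitely many correspondences. Those containing a part of the graph of positive measure are permuted by $\Gamma$. Let $Z$ be one of them. Its stabilizer is ergodic on $Z$ by Lemma 4.1, so almost every point of $Z$ lies on the graph. Both projections of $Z$ therefore have degree one, and (i) follows.

Suppose next that all the cross-ratios are constant. Use three of the fields to identify $\mathbb P(TX)$ birationally with $X\times\mathbb P^1$. Every $\ell_\gamma$ becomes a constant section. Each element of $\Gamma$ permutes these sections, so it acts on the second factor by a constant Möbius transformation. A fixed point of this transformation gives an invariant foliation, and (ii) follows from (5).

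The last assertion follows from (1) and (5). ∎

**Remark 6.2.** Alternative (ii) cannot be omitted. The group $\mathrm{PSL}_2(\mathbb Z)$ acts on the Kummer surface of $C\times C$ for every elliptic curve $C$. Real linear isomorphisms between the curves make all these actions measurably conjugate.

**Remark 6.3.** The theorem also applies to topological conjugacies. An equivariant homeomorphism preserves the type of each element, which can be read from its action on $H^2$. It takes $\mathrm{vol}$ to an ergodic invariant probability measure of full support. Such a measure is absolutely continuous by [CD, Theorem A], so it equals $\mathrm{vol}$.

## 7. Hessian quartic surfaces

Let $S$ be a nonsingular cubic surface with a Sylvester equation
$$\sum_{i=1}^5a_il_i^3=0,\qquad \sum_{i=1}^5 l_i=0,$$
where any four of the linear forms $l_i$ are independent and all $a_i\neq0$. Its Hessian $H$ is given by $\sum 1/(a_il_i)=0$. We call $S$ *general* if it has no nontrivial automorphisms and the minimal resolution $\tilde H$ has Picard number 16.

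The ten edges and ten vertices of the pentahedron give smooth rational curves $T_{ij}$ and $N_{ijk}$ on $\tilde H$. We have $T_{ij}\cdot N_{klm}=1$ if $\{i,j\}\subset\{k,l,m\}$. All other pairs of these curves are disjoint. We use the following results of [DK].

**(a)** A fixed-point-free involution $\sigma$ exchanges $T_{ij}$ with the curve $N_{klm}$ having complementary indices (§1). It is not central in $\operatorname{Aut}(\tilde H)$, since it conjugates the reflections of type (1a) to the different reflections of type (1b) (§8).

**(b)** The twenty curves generate $\operatorname{Pic}(\tilde H)$, and their sum $\Delta$ is ample. The class $\eta$ of a plane section satisfies $5\eta=3\sum N_{ijk}+2\sum T_{ij}$. If $\mathcal T_i=\sum_{j\ne i}T_{ij}$, then the class $\mathcal T_i-\sigma(\mathcal T_i)$ does not depend on $i$ (Lemma 3.1, formulas (3.1) and (3.3), and §8).

**(c)** The group $\operatorname{Aut}(\tilde H)$ embeds in the orthogonal group of the Picard lattice, with image independent of $S$ (Proposition 8.1). Every isometry preserving the ample cone permutes the twenty curves after composition with a suitable automorphism (Lemmas 8.2 and 8.9).

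With indices modulo 5, put
$$F=\sum_i\,(T_{i,i+1}+N_{i,i+1,i+2}),\qquad F'=\sum_i\,(T_{i,i+2}+N_{i,i+2,i+4}).$$
Each is a $\sigma$-invariant cycle of ten curves, and so is a fibre of type $I_{10}$ of an elliptic pencil. The components of each are sections of the other pencil, and $F+F'=\Delta$.

**Lemma 7.1.** *Each of the pencils $|F|$ and $|F'|$ has at most one further reducible fibre, and such a fibre has two components. The group $\operatorname{Aut}(\tilde H)$ contains $\mathbb Z^4$, is not virtually abelian, and leaves no curve invariant.*

*Proof.* Let $R$ be a component of a reducible fibre of $|F|$ other than $F$. Put
$$s_i=R\cdot T_{i-1,i+1},\qquad s_i'=R\cdot\sigma(T_{i-1,i+1}),\qquad c_i=s_i-s_i'.$$
The numbers $s_i$ and $s'_i$ are 0 or 1, because these ten curves are sections. Since $R$ is disjoint from $F$, they determine the class of $R$, and hence $R$ itself. We have
$$R\cdot(\mathcal T_i-\sigma(\mathcal T_i))=c_{i-1}+c_{i+1}.$$
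By (b) this number does not depend on $i$, so all the $c_i$ are equal.

If they vanish, then $\sigma(R)=R$. This is impossible, because $R\cong\mathbb P^1$ and $\sigma$ has no fixed points. So either $(s_i,s_i')=(1,0)$ for all $i$, or $(s_i,s_i')=(0,1)$ for all $i$. There are thus at most two curves $R$. The same argument applies to $F'$ after the relabelling $i\mapsto2i$.

By (2), both Mordell–Weil groups have rank at least $16-2-9-1=4$. By (1), translations of infinite order along the two pencils have no commuting nonzero powers. So $\operatorname{Aut}(\tilde H)$ is not virtually abelian.

Each of the two groups has dense orbits in almost every fibre of its pencil. An invariant curve must therefore lie in fibres of both pencils. It is then orthogonal to the ample class $F+F'$, which is impossible. ∎

**Lemma 7.2.** *Let $S$ and $S'$ be general. Suppose that an isomorphism $\tilde H\to\tilde H'$ takes the twenty curves to the twenty curves. After composition with $\sigma$ if necessary, it is induced by a projective transformation taking $S$ to $S'$.*

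*Proof.* The incidence graph of the curves is connected and bipartite. After composing with $\sigma$ if necessary, the isomorphism takes the curves $N$ to the curves $N$. By (b) it preserves $\eta$, so it comes from a projective transformation $H\to H'$.

This transformation takes edges to edges. It also takes faces to faces, since the faces are the planes spanned by pairs of intersecting edges. After renumbering, it therefore takes each $l_i$ to a multiple of $l_i'$. The multiples are equal, because $\sum l_i=0$ is the only linear relation. The five products $\prod_{j\ne i}l_j$ are linearly independent, as one sees by restricting them to the faces. Comparing the equations of $H$ and $H'$ now shows that $(a_i)$ and $(a_i')$ are proportional. ∎

**Theorem 7.3.** *Let $S$ and $S'$ be general cubic surfaces. Identify $\operatorname{Aut}(\tilde H)$ and $\operatorname{Aut}(\tilde H')$ with one group $\Gamma$ by any isomorphism.*

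(i) *If $S$ is not projectively equivalent to its complex conjugate $\bar S$, then the representation of $\Gamma$ on $L^2_0(\tilde H)$ is irreducible.*

(ii) *If there is a nonzero bounded equivariant operator $L^2_0(\tilde H)\to L^2_0(\tilde H')$, then $S'$ is projectively equivalent to $S$ or to $\bar S$. In particular, this holds if the representations are equivalent, or if the actions are measurably conjugate.*

*Proof.* By Lemma 7.1, Corollary 5.3 applies.

(i) Let $G$ be the group of holomorphic or antiholomorphic automorphisms of $\tilde H$ that commute with some subgroup of finite index in $\Gamma$. An element of $G$ commutes with a translation of infinite order along $|F|$. Almost every fibre is an orbit closure of this translation, so the element preserves the pencil. It also preserves $F$, the only fibre with ten components. Likewise it preserves $F'$, and so it permutes the twenty curves.

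By Lemma 7.2, an antiholomorphic element of $G$ would give a projective equivalence between $S$ and $\bar S$. A holomorphic element is $1$ or $\sigma$, because $S$ has no nontrivial automorphisms. The group $G$ is normalized by $\Gamma$, and $\sigma$ is not central. Hence $G$ is trivial, and the representation is irreducible by Corollary 5.3(ii).

(ii) By Corollary 5.3(i), after replacing $S'$ by its conjugate if necessary, there is an isomorphism $\tilde H\to\tilde H'$. Identify the two Picard lattices by means of the twenty curves. The ample cones then coincide, since each is the Weyl chamber containing $\Delta$. By (c), we can compose the isomorphism with an automorphism so that it takes the twenty curves to the twenty curves. Lemma 7.2 finishes the proof. ∎
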